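\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Cost and Relative Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ball}[2]{\mathcal{N}_{#1}(#2)}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}

\maketitle

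\section{Introduction}

This paper locates the equivalence relations of cost one inside the Bernoulli shift of a relatively hyperbolic group. Every such relation breaks into a hyperfinite piece and countably many pieces each carried by a conjugate of a peripheral subgroup. The peripheral subgroups may be any finitely generated groups. It follows that relative hyperbolicity obstructs fixed price one, and in three standard families we show that it is the only obstruction:
\begin{itemize}
\item a Coxeter group which is not virtually cyclic has fixed price one if and only if it is not hyperbolic relative to proper subgroups;
\item a free-by-cyclic group has fixed price if and only if its monodromy grows polynomially;
\item the fundamental group of a closed orientable aspherical $3$-manifold has fixed price if and only if the manifold has no hyperbolic piece.
\end{itemize}

The mechanism is easiest to see for graphs. A graph with few leaves and few independent cycles consists mostly of long arcs, so deleting a few edges cuts it into finite pieces. A relation of cost one is generated by such a graph. To make this graph resemble the relation at short range we must thicken it with a great many triangles, and it is not clear that it remains easy to cut. We therefore add the triangles a few at a time, and choose new cuts after each addition. Hyperbolicity ensures that, outside the cusps, the part not made of arcs has small density. In a Bernoulli shift a set of small density can be cut at a small fraction of its own size, and this gain pays for the next addition. The choice of action matters: every free-by-cyclic group has free actions of cost arbitrarily close to one.

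Here is the context. Cost was introduced by Levitt and developed by Gaboriau \cite{Gab00}, who asked whether all free probability measure preserving actions of a group have the same cost. For a finitely generated group the Bernoulli shift is the most expensive \cite{AW}. Many groups are known to have fixed price one, see \cite{Gab00,FMW,Slu}. The standard lower bound for cost, one plus the first $\ell^2$-Betti number \cite{Gab02}, cannot distinguish between actions. A recent preprint \cite{OAI} answers Gaboriau's question negatively, using a specially constructed amalgam of a free group with a direct product. As far as I know this is the only example in the literature; \cite[\S1]{DS} describes the present position. We do not use it. Our description of subrelations is a measured analogue of the theorem of Behrstock, Dru\c{t}u and Mosher \cite{BDM} that undistorted thick subsets of a relatively hyperbolic group stay near peripheral cosets.

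The paper is arranged as follows. \S\ref{prelim} recalls what we need about cost and relatively hyperbolic groups. In \S\ref{complexes} we introduce the complexes with which we work, and the moves which thicken them. The main step is in \S\ref{tilings}, where we show how to choose new cuts. It uses folding in the manner of Stallings \cite{Sta}, and of \cite{AO,KW} in the presence of negative curvature, together with a bounded version of Dunwoody's tracks \cite{Dun}. The cusps need separate treatment because they do not have bounded geometry: we count the cusps in which a piece is attached to its neighbours, and ignore the size of each attachment.

The description of subrelations is Theorem \ref{main} in \S\ref{subrelations}, and the three classifications are deduced in \S\ref{price}. Appendix \ref{sparse app} proves the one property of Bernoulli shifts which we use. It is a variant of a theorem of Fr\k{a}czyk \cite{Fra}.

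\section{Preliminaries}
\label{prelim}

\subsection{Cost}

Let $\Gamma$ be a countably infinite group and $(X,\mu)=[0,1]^\Gamma$ its Bernoulli shift. We discard null sets without comment, and so assume the action is free. By a \defn{subrelation} we mean a Borel equivalence relation $\cS$ on a Borel set $U\subset X$ whose classes are infinite and contained in orbits. Its \defn{cost} is the infimum of $\frac12\int_U\deg\,d\mu$ over Borel graphs whose components are the classes. It is \defn{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes.

The following facts are in \cite{Gab00,KM}. Cost is at least $\mu(U)$, and is additive over $\cS$-invariant subsets. There are sets $A\subset U$ of arbitrarily small measure meeting every class, and for any set meeting every class
\begin{equation}
\label{induction}
\cost(\cS)-\mu(U)=\cost(\cS|_A)-\mu(A).
\end{equation}
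We say $\cS$ has \defn{cost one} if $\cost(\cS)=\mu(U)$. The same definitions and facts apply to any probability measure preserving action. A group has \defn{fixed price} if all its free actions have the same cost.

\subsection{Invariant families}

An \defn{invariant family} $S$ is a Borel family $(S_x)_{x\in X}$ of countable sets, with an action of $\Gamma$ covering that on $X$, which admits an equivariant Borel map $S_x\to\Gamma$. We call this map an \defn{anchor}. The \defn{mass} $|S|$ is the expected number of elements anchored at $1$. By the mass transport principle it is independent of the anchor. More generally, suppose an invariant relation pairs each element of $S$ with at least one element of $S'$, and each element of $S'$ with at most $m$ of $S$. Then $|S|\leq m|S'|$. The same principle shows that an equivariant map from a family of finite mass to any family is finite-to-one.

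We usually suppress $x$. The elements anchored at $1$ form a Borel fundamental domain, so choices from countable sets can be made invariantly, and we always make them so. In particular $S$ carries an invariant linear order, and its non-empty finite subsets form an invariant family.

\begin{lemma}
\label{voronoi}
Consider an invariant locally finite graph whose vertices have finite mass. Its infinite components can be partitioned into finite connected sets forming an invariant family of arbitrarily small mass.
\end{lemma}
\begin{proof}
Mark a family of vertices of small mass meeting every infinite component, and send each vertex of such a component to the least of its nearest marked vertices. The fibres are connected and finite.
\end{proof}

The next lemma is special to Bernoulli shifts. It is proved in Appendix \ref{sparse app}.

\begin{lemma}
\label{sparse}
Let $F\subset\Gamma$ be finite and $\theta>0$. For all sufficiently small $\kappa>0$ the following holds. Suppose $|S|\leq\kappa$, and $a,b:S\to\Gamma$ are equivariant with $a(s)^{-1}b(s)\in F$ for all $s$. Then there is an invariant partition of $\Gamma$ into finite sets such that the $s$ for which $a(s)$ and $b(s)$ are separated have mass at most $\theta\kappa$.
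\end{lemma}

An invariant measurable family of closed subspaces $\cK_x\subset\ell^2(S_x)$ has a von Neumann dimension $\dim\cK$. This is the expected sum, over $s$ anchored at $1$, of the squared norm of the projection of $1_s$ to $\cK_x$. It is monotone, $\dim\ell^2(S)=|S|$, and a bounded equivariant operator $\phi$ on $\cK$ satisfies $\dim\cK=\dim\ker\phi+\dim\overline{\phi\cK}$. See \cite{Gab02}.

\subsection{The cusped graph}
\label{cusped}

From now until \S\ref{price} the group $\Gamma$ is finitely generated, and hyperbolic relative to infinite finitely generated subgroups $P_1,\ldots,P_n$, where $n\geq0$. Let $\cH$ be the $1$-skeleton of the cusped space of Groves and Manning \cite[\S3]{GM}. It is a locally finite hyperbolic graph containing a Cayley graph of $\Gamma$, and $\Gamma$ acts freely on its vertices. By a point of $\cH$ we always mean a vertex, and $\ball{L}{p}$ is the closed ball of radius $L$ about $p$.

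The \defn{depth} of $p$ is $\dep p=d(p,\Gamma)$. There are finitely many orbits of each depth. The \defn{horoballs} are the components of the subgraph spanned by the points of positive depth. For a horoball $B$ let $B_k$ be its set of points of depth at least $k$. If $p\in B$ then $d(p,B_k)=\max(0,k-\dep p)$. For large $k$ any two points of $B_k$ are joined by a geodesic of $\cH$ lying in $B_k$ \cite[Lemma 3.26]{GM}.

The boundary $\partial\cH$ is the Bowditch boundary \cite{Bow}. Countably many of its points are \defn{parabolic}, and their stabilisers are the conjugates of the $P_i$. All other stabilisers are virtually cyclic, a term which for us includes finite. Every subgroup is virtually cyclic, or is conjugate into some $P_i$, or contains a non-abelian free group.

Write $(a|b)_o=\frac12(d(o,a)+d(o,b)-d(a,b))$. Fix an integer $\delta\geq1$ such that the statement about $B_k$ holds for $k\geq\delta$, such that
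\begin{equation}
\label{four point}
(a|b)_o\geq\min\{(a|z)_o,(b|z)_o\}-\delta
\end{equation}
for all points, and such that the points at distance $k\leq(a|b)_o$ from $o$ on geodesics $[o,a]$ and $[o,b]$ are always within $\delta$ of each other. The last condition makes triangles $\delta$-slim, and shows that for $p\in[a,b]$ and any $o$
\begin{equation}
\label{midpoint}
d(o,p)\leq\max\{d(o,a)-d(a,p),\ d(o,b)-d(b,p)\}+\delta.
\end{equation}

Call a non-empty set $Q$ \defn{quasiconvex} if every geodesic between two of its points lies within $2\delta$ of it. By slimness this holds if any two points are joined within $Q$ by a chain of at most four geodesics. Say $p$ is \defn{between} $a$ and $b$ if it lies on a geodesic $[a,b]$ at distance at least $5\delta$ from both ends.

\begin{lemma}
\label{convex}
If $Q$ is quasiconvex and $p\in[a,b]$ then
$$
d(p,Q)\leq4\delta+\max\{0,\ d(a,Q)-d(a,p),\ d(b,Q)-d(b,p)\}.
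$$
In particular, if $p$ is between $a$ and $b$ and $d(p,Q)>4\delta$, then $a$ or $b$ is strictly further from $Q$ than $p$ is.
\end{lemma}
\begin{proof}
Let $a'$ and $b'$ be points of $Q$ nearest to $a$ and $b$. Then $p$ is within $2\delta$ of a point $q$ on $[a',b']$, $[a,a']$ or $[b,b']$. In the first case $d(q,Q)\leq2\delta$. In the second $d(q,Q)=d(a,Q)-d(a,q)\leq d(a,Q)-d(a,p)+2\delta$, and the third is symmetric.
\end{proof}

The convex hull of $m$ points of real hyperbolic space has volume $O(m)$ \cite{BE}. We need a substitute which does not rely on bounded geometry.

\begin{lemma}
\label{strands}
Let $T\subset\cH$ be finite and $o\in T$, and choose a geodesic $\gamma_t$ from $o$ to each $t\in T$. There are terminal segments $\sigma_t\subset\gamma_t$, which we call \defn{strands}, such that
\begin{enumerate}
\item every $\gamma_t$ lies within $4\delta$ of the union of the strands;
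\item if $p\in\sigma_s$ and $q\in\sigma_t$ with $s\neq t$, then $p$ is within $3d(p,q)+\delta$ of an end of a strand.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $h=d(o,\cdot)$, and let $k$ range over the non-negative multiples of $\delta$. Put $I_k=\emptyset$ for $k>\max_Th$. Working downwards, put
$$
J_k=I_{k+\delta}\cup\{t\in T\ |\ k\leq h(t)<k+\delta\}
$$
and let $I_k$ be a maximal subset of $J_k$ in which distinct elements satisfy $(s|t)_o<k$. Let $l_t$ be the least $k$ with $t\in J_k$, and let $\sigma_t$ be the part of $\gamma_t$ where $h\geq l_t$. Note that $t\in I_k$ when $l_t<k\leq h(t)$.

We claim that if $h(t)\geq k$ then $(s|t)_o\geq k-\delta$ for some $s\in I_k$. By downward induction some $s'\in J_k$ has $(s'|t)_o\geq k$. By maximality some $s\in I_k$ has $(s|s')_o\geq k$, and (\ref{four point}) gives the claim. Thus a point of $\gamma_t$ with $k\leq h<k+\delta$ is within $4\delta$ of the point of $\sigma_s$ with $h=k$.

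For the second part put $e=d(p,q)$, so that $(s|t)_o\geq(p|q)_o\geq h(p)-e$. No $I_k$ with $k\leq h(p)-e$ contains both $s$ and $t$. Hence $\max(l_s,l_t)>h(p)-e-\delta$. So either $p$ is within $e+\delta$ of the lower end of $\sigma_s$, or $q$ is within $2e+\delta$ of the lower end of $\sigma_t$.
\end{proof}

\section{Complexes over the cusped graph}
\label{complexes}

\subsection{Saturation}

Set $r=1000\delta$. By a \defn{complex} we mean a simplicial complex $Y$ of dimension at most two, with a \defn{position} map from its vertex set $Y^0$ to $\cH$ taking adjacent vertices to points at most $r$ apart. The position map need not be injective. Distances, depths and betweenness of vertices always refer to their positions. A \defn{morphism} is a simplicial map preserving positions.

There are two kinds of \defn{move} which enlarge a complex.
\begin{enumerate}
\item Given a path $a,v,b$ of distinct vertices with $d(a,b)\leq r$, add the triangle $avb$ and its edges.
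\item Given a path from $a$ to $b$ with one or two edges, and a point $p$ between $a$ and $b$ within $r$ of each vertex of the path, cone off the path to a new vertex with position $p$.
\end{enumerate}
A complex is \defn{saturated} if moves of the first kind add nothing, and for every edge $ab$ and point $p$ between $a$ and $b$ there is a triangle $abv$ with $v$ at $p$. The next lemma is a form of Rips' contraction argument.

\begin{lemma}
\label{saturated}
Let $Y$ be saturated, $o\in\cH$ and $h=d(o,\cdot)$. Every path in $Y$ from $u$ to $w$ is homotopic, relative to its ends, to one on which
$$
\max h=\max\{h(u),h(w)\}\qquad\text{and}\qquad\min h\leq(u|w)_o+r.
$$
Every component of $Y$ is simply connected.
\end{lemma}
\begin{proof}
Call an edge short if its length is at most $3r/4$. Any other edge $ab$ can be pushed across a triangle onto two short edges meeting at a midpoint. By (\ref{midpoint}) the midpoint has $h\leq\max\{h(a),h(b)\}-3r/8+\delta$. Among the paths of short edges in the given homotopy class choose one, $v_0,\ldots,v_m$, minimising $\sum(h(v_i)+1)$.

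Suppose an interior vertex $v$, with neighbours $a$ and $b$ on the path, had $h(v)\geq\max\{h(a),h(b)\}-r/8$. Then (\ref{four point}) would give $d(a,b)\leq3r/4+r/8+2\delta\leq r$. We could delete $v$, and subdivide $ab$ if it is not short, reducing the sum. So every interior vertex has a neighbour on the path at which $h$ is greater by more than $r/8$. This proves the statement about the maximum.

Let $h$ be least at $v_j$. Then $h(v_{i+1})>h(v_i)+r/8$ for $j<i<m$, and $(v_i|v_{i+1})_o\geq h(v_i)-r/2$ for $j\leq i<m$. Downward induction using (\ref{four point}) gives $(v_i|w)_o\geq h(v_i)-r/2-\delta$ for $i>j$, and then $(v_j|w)_o\geq h(v_j)-r/2-2\delta$. The same holds with $u$ in place of $w$, so $(u|w)_o\geq h(v_j)-r$.

Finally take $u=w$, with position $o$. Every loop at $u$ is then homotopic to one whose vertices all have position $o$, and such a loop can be shortened across triangles until it is constant.
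\end{proof}

\subsection{Small complexes}

A vertex is \defn{taut} if it is between two of its neighbours, and \defn{loose} otherwise. Morphisms take taut vertices to taut vertices.

We now consider invariant families of complexes, with equivariant positions and morphisms, and continue to call them complexes. Such a complex is \defn{bounded} if there are uniform bounds on the depth of a vertex and on the number of vertices with a given position. It then has bounded degree and finite mass. Let $Z^1(Y)$ be its space of square-summable simplicial $1$-cocycles, and put
$$
\beta(Y)=\dim Z^1(Y)-|Y^0|.
$$
We say $Y$ is \defn{$\epsilon$-small} if it is bounded, $\beta(Y)\leq\epsilon$, and its loose vertices have mass at most $\epsilon$. A \defn{round} consists of performing an invariant family of distinct moves on $Y$ simultaneously.

\begin{lemma}
\label{round}
A round takes an $\epsilon$-small complex to an $\epsilon$-small complex.
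\end{lemma}
\begin{proof}
The new complex is bounded and its new vertices are taut. A cocycle on it is determined by its restriction to the old complex and its value on one edge at each new vertex. So $\beta$ does not increase.
\end{proof}

\section{Tilings}
\label{tilings}

\subsection{Definition}

Fix an integer $\Delta\geq20r$. In this section constants may depend on $\cH$ and $\Delta$, but on nothing else. A vertex is \defn{deep} if its depth is at least $\Delta$, and \defn{shallow} otherwise. A simplex is shallow if all its vertices are. Deep vertices at most $2r$ apart lie over the same horoball.

A \defn{tiling} of a bounded complex is an invariant partition of its vertices into finite sets, the \defn{tiles}, each spanning a connected subgraph. A simplex is \defn{cut} if it meets more than one tile. A \defn{port} is a pair $(\Omega,B)$ of a tile and a horoball such that some cut edge has a vertex in $\Omega$ and a deep vertex, possibly the same one, over $B$. The \defn{complexity} of the tiling is the mass of the cut shallow simplices plus the mass of the ports.

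\subsection{Folding}

A tiling is \defn{embedded} if the position map is injective on each tile.

\begin{lemma}
\label{fold}
An $\epsilon$-small complex with a tiling of complexity less than $c$ has a morphism to an $\epsilon$-small complex with an embedded tiling of complexity less than $c$.
\end{lemma}
\begin{proof}
Call the complex $Y$. Break every tile with more than $K$ vertices into singletons. Since $Y$ has bounded degree and finite mass, the complexity stays below $c$ when $K$ is large.

For a tile $\Omega$ let $\overline\Omega\subset\cH$ be the smallest set containing the positions of $\Omega$ which, whenever it contains $a$ and $b$ with $d(a,b)\leq r$, contains all points between them. Balls of radius $Kr$ have this closure property by Lemma \ref{convex}, so $\overline\Omega$ lies in one. Make $\overline\Omega$ into a complex by taking as simplices all sets of at most three points of diameter at most $r$. It is connected and saturated, hence simply connected.

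Let $Y'$ be the disjoint union of the $\overline\Omega$, together with the images of the cut simplices of $Y$. It is bounded, receives a morphism from $Y$, and is tiled by the $\overline\Omega$ with no increase in complexity. Vertices outside the image of $Y$ are taut, so the mass of loose vertices has not increased.

Let $t$ be the mass of the family of tiles, and $\cK(Y)$ the space of cocycles vanishing on all uncut edges. Tiles are connected, so the restrictions of coboundaries to the uncut edges span a space of dimension $|Y^0|-t$. Therefore $\beta(Y)\geq\dim\cK(Y)-t$. For $Y'$ we have equality, because every cocycle is exact on each tile. Each cut edge of $Y'$ comes from $Y$, so pull-back embeds $\cK(Y')$ in $\cK(Y)$. Hence $\beta(Y')\leq\beta(Y)$.
\end{proof}

\subsection{Tracks}

Most of the shallow part of an embedded tile consists of long thin strips. We cut across these along level sets of a distance function.

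\begin{lemma}
\label{tracks}
There is a constant $C\geq2$ with the following property. Let $Y$ be $\epsilon$-small, with an embedded tiling of complexity at most $c$. Then there is an invariant family of disjoint sets of shallow edges, the \defn{tracks}, and an orientation of their edges, satisfying the conditions below. Here $G$ is the graph formed by the shallow vertices and the shallow edges in no track.
\begin{enumerate}
\item A triangle with an edge in a track has exactly two edges in that track, both pointing towards or both away from their common vertex. Its third edge is in $G$.
\item At most $C$ simplices contain an edge of any given track.
\item There is an invariant family of \defn{active} edges of $G$ containing all edges of its infinite components. The pairs consisting of an active edge and a shallow simplex containing it have mass at most $C(c+\epsilon)$.
\end{enumerate}
\end{lemma}
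\begin{proof}
Regard a tile $\Omega$ as a subset of $\cH$. Let $T$ consist of the loose vertices of $\Omega$, the vertices of $\Omega$ on cut shallow edges, and one point of $B_{\Delta+4\delta}$ for each port $(\Omega,B)$. The pairs $(\Omega,t)$ with $t\in T$ have mass at most $2c+\epsilon$.

Suppose $Q$ is quasiconvex and contains $T$ and all these sets $B_{\Delta+4\delta}$. We claim that $\Omega$ lies within $4\delta$ of $Q$. If not, take $y\in\Omega$ furthest from $Q$. It is not in $T$, so it is taut, and by Lemma \ref{convex} it has a neighbour $a$ still further from $Q$. The edge $ya$ is cut. It is not shallow, since $y\notin T$. So $y$ or $a$ is a deep vertex over the horoball of a port, and is within $4\delta$ of $Q$, a contradiction.

In particular $T$ is non-empty, since otherwise $Q$ could be any point. Choose $o\in T$, put $h=d(o,\cdot)$, and apply Lemma \ref{strands}. The union of the $\gamma_t$ and the above sets $B_{\Delta+4\delta}$ is quasiconvex, and shallow vertices are more than $4\delta$ from the latter. Hence every shallow vertex of $\Omega$ is within $8\delta$ of a strand.

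Let $T^+\supset T$ be the set of ends of strands, so $\#T^+\leq2\#T$. Suppose $L\geq r$ and $d(y,T^+)>8L$. By Lemma \ref{strands} at most one strand meets $\ball{L+8\delta}{y}$. For any point $q$ of that strand and any shallow $u\in\Omega\cap\ball{L}{y}$ we therefore have
\begin{equation}
\label{strip}
d(u,q)\leq|h(u)-h(q)|+16\delta.
\end{equation}

Call a point $q$ of a strand a \defn{gate} if
$$
h(q)\in10r\Z,\qquad d(q,T^+)>40r,\qquad\dep q<\Delta-6r.
$$
Its track consists of the edges $uu'$ with both ends in $\Omega\cap\ball{5r}{q}$ and $h(u)<h(q)\leq h(u')$, oriented from $u$ to $u'$. By (\ref{strip}) these ends are within $2r$ of $q$. Two gates whose tracks share an edge have the same value of $h$ and lie on the same strand, so they coincide. The third vertex of a triangle on $uu'$ is within $3r$ of $q$. It is therefore shallow, and it is in $\Omega$ because $u\notin T$. Exactly two edges of the triangle cross the level $h(q)$, and none crosses another level in $10r\Z$. This proves the first condition. The second holds because balls of radius $3r$ about shallow points have bounded size.

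Call a shallow vertex active if a path of uncut edges of $G$, possibly of length zero, joins it to an end of a cut shallow edge. We claim that an active $y\in\Omega$ is within $2000r$ of $T^+$. Suppose not, and follow such a path from $y$ to its last vertex $y'$ before it first leaves $\ball{200r}{y}$. This part of the path stays within $8\delta$ of one strand $\sigma$, so $|h(y)-h(y')|>198r$. Let $k$ be an integer between $h(y)$ and $h(y')$, differing from each by at least $r$. Then $\sigma$ has a point $q_k$ with $h(q_k)=k$, and the path has an edge crossing the level $k$. By (\ref{strip}) both ends of this edge are within $2r$ of $q_k$. Hence $\dep q_k<\Delta+2r$ and $d(q_k,T^+)>40r$. The edge is in no track, so $q_k$ is not a gate, and $\dep q_k\geq\Delta-6r$ whenever $k\in10r\Z$.

Thus $\sigma$ has a segment of length $100r$ on which $\Delta-11r\leq\dep<\Delta+2r$. It lies in one horoball $B$, and along it the distance to $B_{\Delta+3r}$ stays between $r$ and $14r$. Lemma \ref{convex}, applied at its midpoint, shows that this is impossible. The claim follows.

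Only boundedly many shallow points are within $2000r$ of any point, so the active vertices have mass $O(c+\epsilon)$. Call an edge of $G$ active if it has an active end, in which case both ends are active. A component of $G$ with no active vertex lies in a tile, and so is finite. Each active vertex is in boundedly many uncut simplices, and the cut shallow simplices have mass at most $c$. This proves the third condition.
\end{proof}

\subsection{Reducing the complexity}

\begin{proposition}
\label{reduce}
For every sufficiently small $c>0$ there is an $\epsilon\in(0,c)$ with the following property. Every $\epsilon$-small complex with a tiling of complexity at most $3c$ has a morphism to an $\epsilon$-small complex with a tiling of complexity at most $c$.
\end{proposition}
\begin{proof}
With $C$ as in Lemma \ref{tracks}, put
$$
\epsilon=\frac{c}{2+12C}\qquad\text{and}\qquad\theta=\frac{1}{5C(2+12C)}.
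$$
By Lemma \ref{fold} we may assume the tiling is embedded, with complexity less than $4c$. Choose tracks as in Lemma \ref{tracks}.

Anchor each vertex by means of its position and a fixed equivariant map $\cH\to\Gamma$. The anchors of the ends of a shallow edge differ by an element of a fixed finite set $F$. Apply Lemma \ref{sparse}, with $\kappa=5Cc$, to the pairs in the third part of Lemma \ref{tracks}. This is where $c$ must be small. Call an active edge \defn{bad} if the anchors of its ends are separated. Since $\theta\kappa=\epsilon$, the bad edges and the shallow triangles containing them have total mass at most $\epsilon$. Let $G'$ be $G$ without its bad edges. All components of $G'$ are finite.

Next we perform one round of moves, using every path $a,u,b$ with $u$ shallow and $a\neq b$ deep. If $d(a,b)\leq r$ use a move of the first kind. Otherwise use a move of the second kind, at a midpoint of a geodesic from $a$ to $b$ consisting of deep points. This midpoint is within $r$ of $u$ by (\ref{midpoint}). The resulting complex $Y$ is $\epsilon$-small. No new simplex has two shallow vertices, so the conclusions of Lemma \ref{tracks} persist. Now all deep neighbours of a shallow vertex lie in one component of the graph $G''$ spanned by the deep vertices. We forget the old tiling, and construct a new tiling of $Y$.

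Call the components of $G'$ and $G''$ \defn{blocks}. Only deep blocks can be infinite. An edge in neither graph is bad, or is in a track, or has exactly one deep end. Orient the edges of the last sort towards their deep ends. We divide the edges of the last two sorts into non-empty finite \defn{bundles}. A bundle consists either of all edges of one track running from a given block to a given block, or of all edges from a given shallow block to a given deep one. Let $\cE$ be the family of bundles and $\cF$ that of finite blocks.

The indicator of a bundle is a $1$-cochain. Its coboundary vanishes on every triangle without a bad edge. Indeed, if such a triangle meets the bundle then two of its edges are in the bundle and cancel, and the third lies in $G'$ or $G''$. Let $\cK$ be the closed span of these indicators and of the coboundaries of square-summable functions. Restriction to $G'\cup G''$ kills the indicators, and takes the coboundaries to a space whose closure has dimension $|Y^0|-|\cF|$. Therefore
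$$
\dim\cK\geq|\cE|+|Y^0|-|\cF|.
$$
An element of $\cK$ is a cocycle if its coboundary vanishes on the triangles with a bad edge. For a fixed bad edge, all triangles with a deep third vertex impose the same condition on $\cK$, because these vertices lie in one block. So a family of conditions of mass at most $\epsilon$ suffices. Since $\beta(Y)\leq\epsilon$ we obtain
\begin{equation}
\label{euler}
|\cE|-|\cF|\leq2\epsilon.
\end{equation}

Let $N$ be the multigraph whose vertices are the finite blocks and whose edges are the bundles joining them. Let $\cC$ be its family of finite components. By Lemma \ref{voronoi} we can divide its infinite components into finite connected pieces forming a family of mass at most $\epsilon$. Regard each member of $\cC$ as a piece too. For each piece, take the union of its blocks as a tile. Divide the infinite deep blocks into a further family of tiles of mass at most $\epsilon$. This is the new tiling.

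Choose a spanning tree in each piece, and let $\cE'$ be the family of bundles in none of the trees. The edges of the trees have mass at least $|\cF|-|\cC|-\epsilon$, so (\ref{euler}) gives
\begin{equation}
\label{spare}
|\cE'|\leq3\epsilon+|\cC|.
\end{equation}
To bound $|\cC|$, consider the tile $\Omega$ of a finite component which contains no loose vertex and meets no bad edge. Every edge leaving $\Omega$ belongs to a bundle ending in an infinite deep block. There is at least one such bundle, since otherwise Lemma \ref{convex} would fail at the vertex of $\Omega$ furthest from a distant point. Suppose there is only one, ending over the horoball $B$. Then $\Omega$ has a shallow vertex, which is more than $4\delta$ from $B_{\Delta+4\delta}$, whereas all neighbours of $\Omega$ outside it are within $4\delta$ of this set. Lemma \ref{convex} again fails at the furthest vertex of $\Omega$. So there are at least two such bundles. They belong to $\cE'$ and meet no other component of $N$. Hence $|\cC|\leq\epsilon+2\epsilon+|\cE'|/2$, and with (\ref{spare}) this gives $|\cE'|\leq12\epsilon$.

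It remains to add up the complexity. A cut edge is bad, or belongs to a bundle in $\cE'$, or lies in an infinite deep block. The shallow simplices containing bad edges contribute at most $\epsilon$. Each tile in an infinite deep block has at most one port, and these contribute at most $\epsilon$. A bundle in a track accounts for at most $C$ cut shallow simplices. Any other bundle accounts for at most two ports of the remaining tiles. The total is at most $2\epsilon+12C\epsilon=c$.
\end{proof}

The point is that $\epsilon$ is the same before and after, so the proposition can be applied any number of times.

\begin{corollary}
\label{grow}
Let $c$ and $\epsilon$ be as in Proposition \ref{reduce}. Suppose $Y$ is obtained by finitely many rounds from an $\epsilon$-small complex with a tiling of complexity at most $3c$. Then $Y$ has a morphism to an $\epsilon$-small complex with a tiling of complexity at most $c$.
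\end{corollary}
\begin{proof}
The moves in a round have finite mass and $\mu$ has no atoms, so we may subdivide the rounds until each has mass at most $c/4$. We use induction on their number, starting from the proposition.

Given a suitable morphism $\phi:Y\to Y'$ and a further round on $Y$, perform on $Y'$ the moves determined by the images of the paths involved. A move of the first kind whose path has a degenerate image can be omitted. Then $\phi$ extends to the enlarged complexes, and the target is $\epsilon$-small by Lemma \ref{round}. Make each new vertex a tile. A move adds at most three edges and two triangles, and an edge creates at most two ports. So the complexity is now at most $c+8c/4=3c$, and we apply the proposition again.
\end{proof}

\section{Subrelations of cost one}
\label{subrelations}

For $U\subset X$ put $U_x=\{g\in\Gamma\ |\ g^{-1}x\in U\}$. A subrelation $\cS$ on $U$ amounts to an invariant partition of $U_x$ into infinite \defn{classes}, in which $g$ and $g'$ lie together when $(g^{-1}x,g'^{-1}x)\in\cS$. Each class is a subset of $\cH$, and has a non-empty set of limit points in $\partial\cH$.

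\begin{lemma}
\label{limit}
If $A\subset U$ meets every $\cS$-class, then every class $D\subset U_x$ has the same limit points as $D\cap A_x$.
\end{lemma}
\begin{proof}
Send $g\in D$ to a nearest point $q(g)$ of $D\cap A_x$. This equivariant map is finite-to-one. Fix $o\in D\cap A_x$. If $g_i\to\xi\in\partial\cH$ then $(g_i|q(g_i))_o\geq d(o,q(g_i))/2\to\infty$, so $q(g_i)\to\xi$.
\end{proof}

\begin{proposition}
\label{two points}
A subrelation of cost one whose classes have at least two limit points is hyperfinite.
\end{proposition}
\begin{proof}
Fix $L$ and $\eta>0$. Let $\Pi$ be the family of pairs $(g,g')$ lying in one class with $d(g,g')\leq L$. It has finite mass. We will refine the classes to an invariant partition into finite sets, so that the separated pairs in $\Pi$ have mass less than $3\eta$. This is enough. If $\cS_j$ is the finite relation obtained for $L=j$ and $\eta=2^{-j}$, then the relations $\bigcap_{i\geq j}\cS_i$ increase to $\cS$ by the Borel--Cantelli lemma.

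For $\xi,\zeta\in\partial\cH$ let $(\xi|\zeta)_g$ be the supremum of $\limsup(a_i|b_i)_g$ over sequences $a_i\to\xi$ and $b_i\to\zeta$. It is finite when $\xi\neq\zeta$. Call $g$ \defn{central} if its class has limit points with $(\xi|\zeta)_g<R$, where $R$ is so large that the pairs in $\Pi$ with a non-central member have mass less than $\eta$. Put $L'=L+R+r$ and choose $\Delta>\max(20r,L')$. Then choose $c$ and $\epsilon$ as in Proposition \ref{reduce}, with $c\cdot(\#\ball{2L'}{1})^2<\eta$.

By (\ref{induction}) there are a set $A$ meeting every class, with $\mu(A)<\epsilon$, and an invariant graph $\Phi$ on $A_x$ whose edges have mass less than $\epsilon$ and whose components are the sets $D\cap A_x$. Subdivide each edge of length greater than $r$ along a geodesic, into edges with lengths between $5\delta$ and $r$. This gives a complex. Perform all possible moves on it, repeat indefinitely, and let $Y_\infty$ be the union. It is saturated, and has one component for each class.

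Let $Y_m\subset Y_\infty$ be the part built in the first $m$ rounds from $A_x$ and the edges of $\Phi$ of length at most $m$. These complexes increase to $Y_\infty$. The subdivided graph from which $Y_m$ is built is $\epsilon$-small: it is bounded, its loose vertices lie in $A_x$, and $\beta$ is the mass of its edges minus that of its vertices. Tile it by the points of $A_x$ and the interiors of the subdivided edges. The complexity is at most $2\epsilon$. So by Corollary \ref{grow} each $Y_m$ has a morphism $\phi_m$ to a complex with a tiling of complexity at most $c$.

Suppose $g$ is central, with class $D$. By Lemma \ref{limit} there are $a,b\in D\cap A_x$ with $(a|b)_g<R$. By Lemma \ref{saturated} we can choose a vertex $s(g)$ within $R+r$ of $g$ in the corresponding component of $Y_\infty$. If $(g,g')\in\Pi$ and both are central, the same lemma joins $s(g)$ to $s(g')$ by a path lying over $\ball{L'}{g}$. Fix $m$ so large that such a path exists in $Y_m$ for all these pairs outside a family of mass less than $\eta$.

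Put two central points of a class together if their vertices lie in $Y_m$ and are taken by $\phi_m$ into the same tile. Leave all other points as singletons. The parts are finite, because tiles are finite and $\cH$ is locally finite. If a pair joined by a path as above is separated, then the image of the path contains a cut edge over $\ball{L'}{g}$. This edge is shallow since $\Delta>L'$. Each cut shallow edge is responsible for at most $(\#\ball{2L'}{1})^2$ pairs, so these pairs have mass less than $\eta$.
\end{proof}

\begin{theorem}
\label{main}
Let $\Gamma$ be finitely generated and hyperbolic relative to $P_1,\ldots,P_n$. Let $\cS$ be a subrelation of cost one of its Bernoulli shift, defined on $U$. Then, up to a null set, there is a countable Borel partition $U=U_0\cup U_1\cup\cdots$ such that $U_0$ is $\cS$-invariant, $\cS|_{U_0}$ is hyperfinite, and for $j\geq1$ the relation $\cS|_{U_j}$ is contained in the orbit relation of a conjugate of some $P_i$.
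\end{theorem}
\begin{proof}
The restriction of $\cS$ to an invariant set has cost one. So by Proposition \ref{two points} we may assume that for each $x\in U$ the class of $1$ has a single limit point $\xi(x)$. If $(x,gx)\in\cS$ then $\xi(gx)=g\xi(x)$. Take $U_1,U_2,\ldots$ to be the pre-images of the parabolic points, and $U_0$ the remainder. Each $U_j$ with $j\geq1$ has the required property.

Let $\cS_0\subset\cS|_{U_0}$ consist of the pairs with the same value of $\xi$. There are countably many virtually cyclic subgroups, and on the set where $\xi(x)$ has a given one as stabiliser, $\cS_0$ is contained in its orbit relation. So $\cS_0$ is hyperfinite. By a theorem of Karpinski \cite{Kar} the orbit relation of $\Gamma$ on $\partial\cH$ is an increasing union of finite Borel equivalence relations. Pulling these back exhibits $\cS|_{U_0}$ as an increasing union of relations whose classes are finite unions of $\cS_0$-classes. Finite extensions and increasing unions preserve hyperfiniteness almost everywhere \cite{CFW}.
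\end{proof}

\begin{corollary}
\label{subgroups}
Let $H\leq\Gamma$ be neither virtually cyclic nor conjugate into any $P_i$. Then the Bernoulli shift of $H$ has cost greater than one. In particular, a finitely generated group which is hyperbolic relative to proper subgroups, and is not virtually cyclic, does not have fixed price one.
\end{corollary}
\begin{proof}
The action of $H$ on $X$ is isomorphic to its Bernoulli shift, and the classes are the cosets of $H$. They have at least two limit points, since $H$ fixes no point of $\partial\cH$. As $H$ is not amenable its orbit relation is not hyperfinite. Apply Proposition \ref{two points}.
\end{proof}

\section{Fixed price}
\label{price}

We combine Corollary \ref{subgroups} with the following criteria of Gaboriau \cite[\S VI]{Gab00}, in which $H$ and $H'$ are subgroups, and $g$ an element, of a countable group.
\begin{enumerate}
\item[(a)] Infinite amenable groups have fixed price one.
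\item[(b)] If $H$ and $H'$ have fixed price one and $H\cap H'$ is infinite, then $\langle H,H'\rangle$ has fixed price one.
\item[(c)] If $H$ has fixed price one and $H\cap gHg^{-1}$ is infinite, then $\langle H,g\rangle$ has fixed price one.
\end{enumerate}
Repeated use of (c) shows that a finitely generated group has fixed price one if some normal or finite index subgroup does.

\subsection{An example: Coxeter groups}

Let $(W,S)$ be a Coxeter system with $S$ finite. For $J\subset S$ write $W_J=\langle J\rangle$, and $J^\perp$ for the set of elements of $S-J$ commuting with $J$. Call $J$ spherical if $W_J$ is finite. Caprace's theorem, in the corrected form given in the erratum to \cite{Cap}, says that $W$ is hyperbolic relative to $\{W_K\ |\ K\in\mathcal{T}\}$ provided that
\begin{enumerate}
\item every irreducible affine subset with at least three elements, and every union of two commuting irreducible non-spherical subsets, is contained in a member of $\mathcal{T}$;
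\item distinct members of $\mathcal{T}$ have spherical intersection;
\item if $K\in\mathcal{T}$ and $J\subset K$ is irreducible and non-spherical then $J^\perp\subset K$.
\end{enumerate}

\begin{theorem}
A finitely generated Coxeter group which is not virtually cyclic has fixed price one if and only if it is not hyperbolic relative to proper subgroups.
\end{theorem}
\begin{proof}
One direction is Corollary \ref{subgroups}. For the other we argue as \cite{BHS} does for thickness. Let $\mathcal{T}$ consist of the maximal subsets $K$ such that $W_K$ has fixed price one. Affine subsets are contained in members of $\mathcal{T}$ by (a). Suppose $J$ and $J'$ are non-spherical and commute. Choose $w\in W_J$ of infinite order. Starting from $\langle w\rangle$, criterion (c) allows us to adjoin the elements of $J'$ and then those of $J$. This gives the first condition. The second follows from (b) and maximality, and the third from (c) and maximality. So $W$ is hyperbolic relative to the $W_K$, and these are proper unless $W$ has fixed price one.
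\end{proof}

\subsection{Further examples: mapping tori and $3$-manifolds}

Suppose $\Gamma$ has a subgroup $H$ of index $k$ with $m$ generators. By (\ref{induction}) the action on $X\times\Gamma/H$ has cost at most $1+(m-1)/k$. Hence, if a finite index subgroup maps onto $\Z$ with finitely generated kernel, there are free actions of cost arbitrarily close to one. For such groups fixed price is the same as fixed price one.

\begin{theorem}
Let $\varphi$ be an automorphism of a free group $F_m$ of finite rank. Then $F_m\rtimes_\varphi\Z$ has fixed price if and only if $\varphi$ grows polynomially.
\end{theorem}
\begin{proof}
If $\varphi$ does not grow polynomially then it grows exponentially, and the group is hyperbolic relative to proper subgroups \cite{GL,Gho,DL}. Corollary \ref{subgroups} applies.

Otherwise we use the cyclic hierarchy, as in the proof of thickness in \cite{Hag}. By \cite{BFH} a power of $\varphi$ is represented by a self-map of a finite graph which fixes the vertices and takes the $i$th edge $E_i$ to $u_iE_iv_i$, where $u_i$ and $v_i$ are loops in the earlier edges. Build the mapping torus starting from the circles over the vertices, adding one edge at a time. Each step amalgamates two fundamental groups, or forms an HNN extension of one, along infinite cyclic subgroups. By (a), (b) and (c) the result has fixed price one. It has finite index in $F_m\rtimes_\varphi\Z$.
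\end{proof}

\begin{theorem}
Let $M$ be a compact connected orientable irreducible $3$-manifold, with empty or toral boundary and infinite fundamental group. Then $\pi_1M$ has fixed price if and only if the geometric decomposition of $M$ has no hyperbolic piece.
\end{theorem}
\begin{proof}
The group of a non-hyperbolic piece is amenable or has an infinite cyclic normal subgroup, so it has fixed price one. The pieces are glued along $\pi_1$-injective tori, so if none is hyperbolic then (b) and (c) apply.

If there is a hyperbolic piece then $\pi_1M$ is hyperbolic relative to proper subgroups by Dahmani's combination theorem \cite{Dah}, and $M$ has a finite cover which fibres over the circle \cite{Agol,Wise,PW}. See \cite{AFW} for an account of both facts. Corollary \ref{subgroups} shows that $\pi_1M$ does not have fixed price.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Infinite groups with property (T) have free actions of cost arbitrarily close to one \cite{HP}. So no such group which is hyperbolic relative to proper subgroups has fixed price.
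\item We have not computed the cost of the Bernoulli shift. In particular we do not decide which relatively hyperbolic Coxeter groups have fixed price greater than one.
\item Rank gradient is governed by the cost of profinite actions \cite{AN}. Our results do not address it, because we have no analogue of Lemma \ref{sparse} for those actions.
\end{enumerate}
\end{remarks}

\appendix

\section{Sparse families}
\label{sparse app}

We prove Lemma \ref{sparse}. The idea is that a rare event singles out the coordinates which carry information about it, and that overlapping rare events single out nearly the same coordinates. This comes from Fr\k{a}czyk's entropy support maps \cite{Fra}, see also \cite{CHV}. He deduces that sparse factors of iid on exact groups are approximately hyperfinite. We need no uniform bound on the size of the parts, and so do not need exactness.

We may assume $\theta\leq1$. Identify $X$ with $\{0,1\}^{\Gamma\times\N}$. Let $w_{g,g'}(x)$ be the number of $s\in S_x$ with $a(s)=g$ and $b(s)=g'$. Approximate the functions $w_{1,g}$, for $g\in F$, by $\N$-valued functions of finitely many bits, with total $L^1$ error at most $\theta\kappa/2$, and extend equivariantly. It suffices to make the separated mass at most $\theta\kappa/2$ for these new weights. They depend only on bits indexed by $I=\Gamma\times\{0,\ldots,N\}$ for some $N$. Use the remaining bits to produce, equivariantly and independently, a random linear order on $I$ and independent standard exponential variables $(e_i)_{i\in I}$.

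Fix the order. Let $u\neq0$ be an $\N$-valued function of finitely many bits in $I$, and let $\Prob^u$ be the probability measure with density $u/\E u$. Where $u>0$, define a finitely supported vector $z^u\in\ell^2(I)$ by
$$
z^u_i=2\,\Prob^u(x_i=1\ |\ \text{earlier bits})-1.
$$
Then $u/\E u=\prod_i(1\pm z^u_i)$, with a plus sign when $x_i=1$. Under $\Prob^u$ the $i$th factor has conditional mean $1+(z^u_i)^2$. So $(u/\E u)\prod_i(1+(z_i^u)^2)^{-1}$ has mean one, and since $u\geq1$ almost surely,
\begin{equation}
\label{large}
\E^u\exp(-\|z^u\|^2)\leq\E u.
\end{equation}
Suppose $w\leq u$ is another such function. The relative entropy of $\Prob^w$ with respect to $\Prob^u$ is at most $\log(\E u/\E w)$. By the chain rule and Pinsker's inequality it is at least $\frac12\E^w\|z^w-z^u\|^2$. Hence
\begin{equation}
\label{close}
\E\left[w\,\|z^w-z^u\|^2\right]\leq2\,\E w\,\log(\E u/\E w)\leq\E u.
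\end{equation}

Let $u_g=\sum_{g'}(w_{g,g'}+w_{g',g})$ be the total weight at $g$. Its mean $m$ is at most $4\kappa$, and we may assume $m>0$. Write $z(g)$ for $z^{u_g}$. Since $w_{1,g}$ is at most both $u_1$ and $u_g$, two applications of (\ref{close}) and the Cauchy--Schwarz inequality give
$$
\E\left[w_{1,g}\,\|z(1)-z(g)\|\right]\leq2m.
$$
For any $M>0$, (\ref{large}) bounds the integral of $u_1$ over the event $\|z(1)\|^2<M$ by $e^Mm^2$.

Define a probability measure on $I$ by $\nu_g(i)=z(g)_i^2/\|z(g)\|^2$. Where this is undefined use the point mass at $(g,0)$. When $w_{1,g}>0$ and $z(1)\neq0$ we have
$$
\|\nu_1-\nu_g\|_1\leq4\,\|z(1)-z(g)\|/\|z(1)\|.
$$
Let $\chi(g)$ be the index $i$ minimising $e_i/\nu_g(i)$. This is a standard coupling, see \cite{AS}. Given the measures, the probability that $\chi(1)=\chi(g)=i$ is at least $\min(\nu_1(i),\nu_g(i))/\sum_j\max(\nu_1(j),\nu_g(j))$. Summing over $i$ shows that $\chi(1)\neq\chi(g)$ with probability at most $\|\nu_1-\nu_g\|_1$.

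The map $\chi:\Gamma\to I$ is equivariant, so its fibres are finite. We take them as the partition. The separated mass is at most
$$
e^Mm^2+\frac{8m\,\#F}{\sqrt M}\ \leq\ \left(16e^M\kappa+\frac{32\,\#F}{\sqrt M}\right)\kappa.
$$
Choose $M$ large in terms of $F$ and $\theta$. This is then at most $\theta\kappa/2$ for all sufficiently small $\kappa$, as required.

\begin{thebibliography}{99}
\small

\bibitem{AN} M.~Ab\'ert and N.~Nikolov. Rank gradient, cost of groups and the rank versus Heegaard genus problem. \emph{J. Eur. Math. Soc.} 14, 2012.

\bibitem{AW} M.~Ab\'ert and B.~Weiss. Bernoulli actions are weakly contained in any free action. \emph{Ergodic Theory Dynam. Systems} 33, 2013.

\bibitem{Agol} I.~Agol. The virtual Haken conjecture. \emph{Doc. Math.} 18, 2013.

\bibitem{AS} O.~Angel and Y.~Spinka. Pairwise optimal coupling of multiple random variables. Preprint, 2019.

\bibitem{AO} G.~Arzhantseva and A.~Ol'shanskii. The class of groups all of whose subgroups with lesser number of generators are free is generic. \emph{Math. Notes} 59, 1996.

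\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton. \emph{$3$-manifold groups}. European Mathematical Society, 2015.

\bibitem{BDM} J.~Behrstock, C.~Dru\c{t}u and L.~Mosher. Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity. \emph{Math. Ann.} 344, 2009.

\bibitem{BHS} J.~Behrstock, M.~Hagen and A.~Sisto. Thickness, relative hyperbolicity, and randomness in Coxeter groups. With an appendix written jointly with P.-E.~Caprace. \emph{Algebr. Geom. Topol.} 17, 2017.

\bibitem{BE} I.~Benjamini and R.~Eldan. Convex hulls in the hyperbolic space. \emph{Geom. Dedicata} 160, 2012.

\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel. The Tits alternative for $\mathrm{Out}(F_n)$, I and II. \emph{Ann. of Math.} 151, 2000, and 161, 2005.

\bibitem{Bow} B.~Bowditch. Relatively hyperbolic groups. \emph{Internat. J. Algebra Comput.} 22, 2012.

\bibitem{Cap} P.-E.~Caprace. Buildings with isolated subspaces and relatively hyperbolic Coxeter groups. \emph{Innov. Incidence Geom.} 10, 2009. Erratum appended to arXiv:math/0703799.

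\bibitem{CFW} A.~Connes, J.~Feldman and B.~Weiss. An amenable equivalence relation is generated by a single transformation. \emph{Ergodic Theory Dynam. Systems} 1, 1981.

\bibitem{CHV} E.~Cs\'oka, V.~Harangi and B.~Vir\'ag. Entropy and expansion. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.

\bibitem{Dah} F.~Dahmani. Combination of convergence groups. \emph{Geom. Topol.} 7, 2003.

\bibitem{DL} F.~Dahmani and R.~Li. Relative hyperbolicity for automorphisms of free products. arXiv:1901.06760.

\bibitem{DS} M.~Donoso-Echenique and E.~Silva. The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups. arXiv:2610.29502.

\bibitem{Dun} M.~Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.} 81, 1985.

\bibitem{Fra} M.~Fr\k{a}czyk. Infinitesimal containment and sparse factors of iid. arXiv:2512.09301.

\bibitem{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens. Poisson--Voronoi tessellations and fixed price in higher rank. Preprint, 2023.

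\bibitem{Gab00} D.~Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. \emph{Invent. Math.} 139, 2000.

\bibitem{Gab02} D.~Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. \emph{Publ. Math. IH\'ES} 95, 2002.

\bibitem{GL} F.~Gautero and M.~Lustig. The mapping-torus of a free group automorphism is hyperbolic relative to the canonical subgroups of polynomial growth. arXiv:0707.0822.

\bibitem{Gho} P.~Ghosh. Relative hyperbolicity of free-by-cyclic extensions. arXiv:1802.08570.

\bibitem{GM} D.~Groves and J.~Manning. Dehn filling in relatively hyperbolic groups. \emph{Israel J. Math.} 168, 2008.

\bibitem{Hag} M.~Hagen. A remark on thickness of free-by-cyclic groups. arXiv:1907.04430.

\bibitem{HP} T.~Hutchcroft and G.~Pete. Kazhdan groups have cost 1. \emph{Invent. Math.} 221, 2020.

\bibitem{KW} I.~Kapovich and R.~Weidmann. Freely indecomposable groups acting on hyperbolic spaces. \emph{Internat. J. Algebra Comput.} 14, 2004.

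\bibitem{Kar} C.~Karpinski. Hyperfiniteness of boundary actions of relatively hyperbolic groups. Preprint, 2022.

\bibitem{KM} A.~Kechris and B.~Miller. \emph{Topics in orbit equivalence}. Lecture Notes in Mathematics 1852, Springer, 2004.

\bibitem{OAI} OpenAI. A group without fixed price. Preprint, github.com/openai/math, October 2026.

\bibitem{PW} P.~Przytycki and D.~Wise. Mixed $3$-manifolds are virtually special. \emph{J. Amer. Math. Soc.} 31, 2018.

\bibitem{Slu} R.~Slutsky. A product-neighbourhood criterion for fixed price one. arXiv:2607.20273.

\bibitem{Sta} J.~Stallings. Topology of finite graphs. \emph{Invent. Math.} 71, 1983.

\bibitem{Wise} D.~Wise. \emph{The structure of groups with a quasiconvex hierarchy}. Annals of Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
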